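\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem*{question}{Question}
\newcommand{\Mod}{{\rm Mod}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\EZ}{\mathcal{EZ}}
\newcommand{\D}{\mathbb D}
\newcommand{\Z}{\mathbb Z}
\parskip=\medskipamount

\begin{document}
\title[An optimal $\EZ$-ball]{An optimal $\EZ$-ball for the mapping class group, and groups without a $\cZ$-structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a surface of genus $g$ with $m$ punctures and $3g-3+m\geq 3$, we compactify the thick part of Teichm\"uller space to a closed ball of dimension $6g-6+2m$ which is an $\EZ$-structure for the mapping class group. No smaller ball has this property. The action on the boundary is minimal and strongly proximal, and the structure restricts to the fixed point sets of finite subgroups. We also answer a question of Bestvina: there are a finite aspherical $2$-complex and a closed aspherical $4$-manifold whose fundamental groups have no $\cZ$-structure.
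\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be an oriented surface of genus $g$ with $m$ punctures, where $3g-3+m\geq 1$. Its \emph{mapping class group} $\Mod(S)$ acts properly on Teichm\"uller space, a cell of dimension $6g-6+2m$. To obtain a compact quotient one passes to the \emph{thick part} $\cT_\epsilon(S)$, which consists of the marked hyperbolic surfaces without closed geodesics shorter than $\epsilon$. By a \emph{cocompact model} for a group $G$ we mean a $G$-CW-complex with finite stabilizers and finitely many orbits of cells in which every finite subgroup has a contractible fixed point set.

\begin{theorem}[Ji--Wolpert \cite{JW10}]\label{jw}
For small $\epsilon>0$, the space $\cT_\epsilon(S)$ is a manifold with boundary. It has an invariant triangulation and is a cocompact model for $\Mod(S)$.
\end{theorem}

We fix such an $\epsilon$ and study compactifications of $\cT_\epsilon(S)$ of the following kind, introduced by Bestvina \cite{B96} and by Farrell and Lafont \cite{FL05}.

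\begin{defi}\label{ez}
A \emph{$\cZ$-structure} for a group $G$ is a pair $(\overline X,Z)$ of compact metrizable spaces such that the following holds for $X=\overline X\setminus Z$.
\begin{enumerate}
\item $\overline X$ is finite dimensional, contractible and locally contractible.
\item $Z$ is a \emph{$\cZ$-set}: there is a homotopy $\Psi_t$ of $\overline X$ with $\Psi_0={\rm Id}$ and $\Psi_t(\overline X)\subset X$ for $t>0$.
\item $G$ acts on $X$ properly discontinuously and cocompactly.
\item For compact $K\subset X$ and $\delta>0$, only finitely many translates of $K$ have diameter at least $\delta$ in $\overline X$.
\end{enumerate}
It is an \emph{$\EZ$-structure} if the action extends to $\overline X$. We call an $\EZ$-structure \emph{strong} if for every finite subgroup $F<G$, the pair of fixed point sets $(\overline X{}^F,Z^F)$ satisfies (1) and (2).
\end{defi}

By (4), the boundary $Z$ of an $\EZ$-structure is \emph{small}: it compactifies $G$ in such a way that left translations extend by the given action and right translations extend by the identity. An action on a compact space is \emph{minimal} if all orbits are dense. It is \emph{strongly proximal} if every orbit closure of probability measures contains a point mass, and \emph{topologically free} if no nontrivial element fixes a nonempty open set pointwise.

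Hamenst\"adt \cite[Theorem 4]{H25} compactifies $\cT_\epsilon(S)$ to an $\EZ$-structure whose boundary has these three properties. Using the stabilization procedure of \cite{FL05}, she deduces for $3g-3+m\geq 3$ an $\EZ$-structure on the closed ball $\D^{6g-4+2m}$, and she asks for the least dimension of such a ball. Our main result answers this question in the same range. Its proof does not use \cite{H25}.

\begin{theorem}\label{main}
There is a compactification $\overline{\cT}(S)=\cT_\epsilon(S)\cup Z$ such that the following holds.
\begin{enumerate}
\item $(\overline{\cT}(S),Z)$ is a strong $\EZ$-structure for $\Mod(S)$. In particular, $Z$ is a small boundary.
\item The action on $Z$ is minimal and strongly proximal. Its kernel is the maximal finite normal subgroup, and the quotient by the kernel acts topologically freely.
\item If $3g-3+m\geq 3$, then $\overline{\cT}(S)$ is homeomorphic to $\D^{6g-6+2m}$, with boundary sphere $\partial\cT_\epsilon(S)\cup Z$. No ball of smaller dimension carries a $\cZ$-structure for $\Mod(S)$.
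\end{enumerate}
\end{theorem}

The kernel in (2) is trivial except for the finitely many surfaces with a central hyperelliptic involution. Such an involution acts trivially on the boundary of every $\EZ$-structure. The lower bound in (3) comes from a theorem of Despotovic \cite{De06}; our contribution is that it is attained.

Theorem \ref{main} follows from two general results. A \emph{conical bicombing} on a metric space $(E,d)$ is a choice of constant speed geodesics $\sigma(x,y,\cdot):[0,1]\to E$ from $x$ to $y$ such that
\[d(\sigma(x,y,t),\sigma(x',y',t))\leq (1-t)\,d(x,x')+t\,d(y,y').\]
An isometric action on $E$ is \emph{metrically proper} if for every bounded set $B$, only finitely many group elements $h$ satisfy $hB\cap B\neq\emptyset$. The space $E$ need not be locally compact.

\begin{theorem}\label{conical}
Let an infinite group $G$ act isometrically, metrically properly and coboundedly on a complete metric space with an equivariant conical bicombing.
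\begin{enumerate}
\item $G$ has a cocompact model, and every cocompact model $X$ can be compactified to a strong $\EZ$-structure $(\overline X,Z)$.
\item If $G$ contains a Morse element and is not virtually cyclic, then its action on this space $Z$ has the properties in part (2) of Theorem \ref{main}.
\end{enumerate}
\end{theorem}

By \cite{HHP23,La13}, the hypothesis holds for all infinite hierarchically hyperbolic groups. Part (1) has several close predecessors. Descombes and Lang \cite{DL15} and Danielski \cite{Dan25} treat consistent bicombings, and Basso \cite{Ba24} treats conical bicombings on proper spaces. Durham, Minsky and Sisto \cite{DMS25} construct $\cZ$-structures for colorable hierarchically hyperbolic groups. Engel and Wulff \cite{EW23} obtain $\cZ$-structures from coherent and expanding combings, and they list hierarchically hyperbolic groups among their examples. Our proof produces a combing of their type from the conical inequality alone, without consistency or local compactness. It is explicit enough to control finite subgroups and the dynamics.

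\begin{theorem}\label{ball}
Let a torsion free group act freely, simplicially and cocompactly on a contractible triangulated manifold $M$ of dimension $n\geq 6$ whose boundary is nonempty, connected and simply connected. If $\overline M=M\cup Z$ is a $\cZ$-structure for this action, then $\overline M$ is a closed $n$-ball with boundary $\partial M\cup Z$.
\end{theorem}

As in \cite{AG99,FL05}, the proof relies on the recognition of manifolds among homology manifolds. The new point is that simple connectivity of $\partial M$ makes stabilization unnecessary. The theorem applies to every $\cZ$-structure on $\cT_\epsilon(S)$. Together with the results of \cite{H25}, it lowers the dimension of the sphere in Corollary 8 of that article by two.

\begin{coro}\label{curve}
If $3g-3+m\geq 3$, then the compactification of \cite{H25} is a closed ball as well, and the Gromov boundary of the curve complex of $S$ embeds in $S^{6g-7+2m}$.
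\end{coro}

One would like to remove the curvature hypothesis from part (1) of Theorem \ref{conical}. Bestvina asked whether every group with a finite classifying space has a $\cZ$-structure \cite[Section 3.1]{B96}, see also \cite{DMS25,Dan25}. The answer is negative, even if the action is not required to extend.

\begin{theorem}\label{counter}
\begin{enumerate}
\item There is a group with an aspherical presentation on $12$ generators and $33$ relators which has finite asymptotic dimension and no $\cZ$-structure.
\item In every dimension $d\geq 4$ there is a closed aspherical manifold whose fundamental group has no $\cZ$-structure.
\end{enumerate}
\end{theorem}

The dimensions two and four are optimal, since free groups of finite rank and closed $3$-manifold groups have $\cZ$-structures \cite{GHP24}.

\subsection*{Description of the boundary}
Fix a basepoint in $E$. Move a point towards the basepoint along the bicombing, but start afresh along the bicombing whenever a sphere of integral radius is reached. This defines retractions onto the balls of radius $n$ which are compatible with each other and still contract distances. The boundary is the inverse limit of the spheres. The spheres need not be compact, but their inverse limit is. We do not compare this boundary with those of \cite{H25,DMS25}.

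\subsection*{Overview of the article}
Sections \ref{sec:small} and \ref{sec:dyn} contain the two parts of Theorem \ref{conical}. Theorem \ref{ball} is shown in Section \ref{sec:ball} and Theorem \ref{counter} in Section \ref{sec:counter}. These two sections can be read independently of the others. We return to the mapping class group in Section \ref{sec:main}.

\section{A small boundary from a conical bicombing}\label{sec:small}

In this section we prove part (1) of Theorem \ref{conical}. Let $G$ act on $(E,d,\sigma)$ as in the theorem. Fix a basepoint $v\in E$ and write $|x|=d(v,x)$. Choose $D>0$ so that the open balls $B_h=B(hv,D)$, $h\in G$, cover $E$. By metric properness, a bounded set meets only finitely many of them, and the cover has finite multiplicity.

\subsection{Cocompact models}
Call a subset of $E$ \emph{convex} if it contains the $\sigma$-geodesics between its points. Balls and fixed point sets of subgroups are convex, and nonempty convex sets are contractible. We use the following fact: a finite group of isometries of a nonempty complete space with an equivariant conical bicombing has a fixed point. See \cite[Proposition 1.3]{Dan25}, and \cite[Proposition 1.2]{La13} for the case of injective spaces.

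\begin{lemma}\label{model}
$G$ has a cocompact model. For every cocompact model $X$ there are continuous equivariant maps $\iota:X\to E$ and $\pi:E\to X$ and an equivariant homotopy $J_t$ from $J_0=\pi\iota$ to $J_1={\rm Id}$. The map $\pi$ sends bounded sets to relatively compact sets.
\end{lemma}
\begin{proof}
Let $N$ be the nerve of the family $(B_h)_{h\in G}$. It is locally finite, and $G$ acts on it properly and cocompactly. Normalizing the functions $\max\{0,D-d(hv,\cdot)\}$ gives an equivariant map $\pi:E\to N$ which sends bounded sets into finite subcomplexes.

For a simplex $\tau$ put $B_\tau=\bigcap_{h\in\tau}B_h$. The stabilizer of $\tau$ has a fixed point in $B_\tau$, since it preserves a nonempty intersection of slightly smaller closed balls. The fixed point sets in $B_\tau$ of its subgroups are therefore contractible. By induction over the skeleta of the barycentric subdivision, we obtain an equivariant map $\iota:N\to E$ which sends each simplex $\tau_0\subset\dots\subset\tau_k$ into $B_{\tau_0}$.

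For $x$ in this simplex, both $x$ and $\pi\iota(x)$ have positive barycentric coordinates at the vertices of $\tau_0$. The normalized coordinatewise minimum of $x$ and $\pi\iota(x)$ thus defines an equivariant map which is linearly homotopic both to ${\rm Id}$ and to $\pi\iota$. In particular, for finite $F<G$ the identity of $N^F$ factors up to homotopy through the contractible set $E^F$. So $N$ is a cocompact model. Any other cocompact model is equivariantly homotopy equivalent to $N$.
\end{proof}

Fix $X,\iota,\pi,J$. Preimages of bounded sets under $\iota$ are relatively compact. By equivariance and coboundedness, $d(\iota\pi(x),x)$ is bounded on $E$.

\subsection{Retractions onto balls}
For $a\in E$ and an integer $n\geq 0$, put $\rho^a_n(x)=x$ if $d(a,x)\leq n$, and $\rho_n^a(x)=\sigma(a,x,n/d(a,x))$ otherwise. Define
\[r_n^a=\rho_n^a\circ\rho_{n+1}^a\circ\rho^a_{n+2}\circ\cdots,\qquad r_n=r_n^v.\]
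On a bounded set this is a finite composition, so $r_n^a$ is continuous. We have $r^a_kr^a_n=r^a_k$ for $k\leq n$, and $hr_n^a=r_n^{ha}h$ for $h\in G$. Each step decreases the distance to $a$ by exactly the distance travelled. Hence the points $r_n^ax$ lie on a geodesic from $a$ to $x$, at distance $\min\{n,d(a,x)\}$ from $a$. We denote such a geodesic by $[a,x]$.

\begin{lemma}\label{estimate}
For all $a,b,x,y\in E$ the following holds.
\begin{enumerate}
\item $d(r_k^ax,r_k^ay)\leq\frac kn\, d(r_n^ax,r_n^ay)$ if $k<n\leq\min\{d(a,x),d(a,y)\}$.
\item $d(r_n^ax,r_n^by)\leq 2d(x,y)+d(a,b)+2$ for all $n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $e_j=d(r_j^ax,r_j^by)$ and $l=\lfloor\min\{d(a,x),d(b,y)\}\rfloor$. For $j<l$ we have $r_j^ax=\sigma(a,r_{j+1}^ax,\frac j{j+1})$, and likewise for $b,y$. Therefore
\[e_j\leq\tfrac j{j+1}\,e_{j+1}+\tfrac1{j+1}\,d(a,b)\qquad(j<l).\]
For $a=b$ this gives (1). For $n\geq l$ we have
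\[e_n\leq d(x,y)+(d(a,x)-l)+(d(b,y)-l)\leq 2d(x,y)+d(a,b)+2.\]
The first inequality propagates this bound to all $n<l$.
\end{proof}

For sequences in $E$ write $(x_i)\sim(y_i)$ if $|x_i|,|y_i|\to\infty$ and $d(r_kx_i,r_ky_i)\to0$ for every $k$.

\begin{lemma}\label{asymp}
The relation $\sim$ does not depend on the basepoint, and hence it is $G$-invariant. If $|x_i|\to\infty$, then each of the following conditions implies $(x_i)\sim(y_i)$.
\begin{enumerate}
\item $d(x_i,y_i)=o(|x_i|)$.
\item $d(x_i,[v,y_i])=o(|x_i|)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $(x_i)\sim(y_i)$ and $a\in E$. For fixed $n$ and large $i$, part (2) of Lemma \ref{estimate} gives $d(r_n^ax_i,r_n^ay_i)\leq 2|a|+5$. Part (1) then gives $\limsup_i d(r_k^ax_i,r_k^ay_i)\leq k(2|a|+5)/n$, and $n>k$ is arbitrary.

For (1), combine both parts of Lemma \ref{estimate} with $n=\lfloor|x_i|/2\rfloor$. In case (2), there are $n_i\to\infty$ with $d(x_i,r_{n_i}y_i)=o(|x_i|)$. Now use (1) and $r_kr_{n_i}=r_k$.
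\end{proof}

\subsection{The compactification}
Let $X^+$ be the one-point compactification of $X$. Embed $X$ in $X^+\times\prod_{n\geq0}E$ by $x\mapsto(x,(r_n\iota x)_n)$. Let $\overline X$ be the closure of the image, and put $Z=\overline X\setminus X$. Then $X$ is open and dense in the metrizable space $\overline X$. The coordinates $p_n:\overline X\to E$ satisfy $p_k=r_kp_n$ for $k\leq n$ and $d(p_nx,p_{n+1}x)\leq 1$. For $z\in Z$ we have $|p_nz|=n$.

For points $y_i\in E$ and $z\in Z$, we write $y_i\to z$ if $|y_i|\to\infty$ and $r_ky_i\to p_kz$ for all $k$. By Lemma \ref{asymp}, this is equivalent to $\pi y_i\to z$ in $\overline X$. Two such sequences have the same limit if and only if they are related by $\sim$.

\begin{proposition}\label{isez}
$(\overline X,Z)$ is a strong $\EZ$-structure for $G$.
\end{proposition}
\begin{proof}
\emph{Compactness.} As $E$ is complete, it suffices to show that $r_k\iota(X)$ is totally bounded for each $k$. Let $n>k$. The points $x\in X$ with $|\iota x|\leq n$ form a compact set. For all other $x$, the point $r_n\iota x$ lies in one of finitely many balls $B_h$. By Lemma \ref{estimate}, $r_k\iota x$ then lies in one of finitely many sets of diameter at most $2Dk/n$.

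\emph{Dimension} (compare \cite{Mo16}). The open sets $Z\cap p_n^{-1}(B_h)$ cover $Z$, with a bound on the multiplicity which does not depend on $n$. Their images under $p_k$ have diameter at most $2Dk/n$, so the mesh tends to zero as $n\to\infty$. Thus $\dim Z<\infty$, and $\dim\overline X<\infty$ by the countable sum theorem.

\emph{The action.} By Lemma \ref{asymp}, whether two sequences in $X$ converge to a common point of $Z$ does not depend on the basepoint and is preserved by $G$. Hence the compactification does not depend on the basepoint, and every element of $G$ extends to a homeomorphism of $\overline X$. Let $K\subset X$ be compact and let $x_i,y_i\in h_iK$ with $x_i\to z\in Z$. Then $d(\iota x_i,\iota y_i)$ is bounded, so $y_i\to z$. By compactness of $\overline X$, this is condition (4) of Definition \ref{ez}.

\emph{The homotopy.} For $s\in[n,n+1]$ and $x\in\overline X$, put $P_s(x)=\sigma(p_nx,p_{n+1}x,s-n)$. Let $\ell(x)=|\iota x|+1$ on $X$ and $\ell=\infty$ on $Z$. If $x\in X$ and $s\geq\ell(x)$, then $P_s(x)=\iota x$. Define $\Phi_\infty={\rm Id}$ and, for $0\leq s<\infty$,
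\[\Phi_s(x)=\begin{cases}\pi P_s(x)&\text{if }s\leq\ell(x),\\
J_{\min\{1,\,s-\ell(x)\}}(x)&\text{if }s\geq\ell(x).\end{cases}\]
Then $\Phi_0$ is constant, and $\Phi_s(\overline X)\subset X$ for $s<\infty$. Continuity on $\overline X\times[0,\infty]$ is clear except at the points $(z,\infty)$ with $z\in Z$.

So let $x_i\to z$ and $s_i\to\infty$. We may assume that all $s_i$ are finite and that the same case of the definition applies for all $i$. In the second case, $x_i$ and $\Phi_{s_i}(x_i)$ lie in a common translate of a fixed compact set, so $\Phi_{s_i}(x_i)\to z$. In the first case, put $y_i=p_{\lfloor s_i\rfloor}x_i$. Then $|y_i|\to\infty$, and for fixed $k$ and large $i$ we have $r_ky_i=p_kx_i\to p_kz$. Thus $y_i\to z$. Since $d(P_{s_i}(x_i),y_i)\leq1$, we again have $\Phi_{s_i}(x_i)\to z$.

It follows that $\overline X$ is contractible and that $Z$ is a $\cZ$-set. Moreover, the identity of $\overline X$ is homotopic, by arbitrarily small homotopies, to maps which factor through the absolute neighborhood retract $X$. By Hanner's theorem \cite{Han51}, a compact metric space with this property is an absolute neighborhood retract. In particular, $\overline X$ is locally contractible.

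Finally let $F<G$ be finite, and choose the basepoint in $E^F$. Then $\Phi$ is $F$-equivariant, and the preceding paragraph applies to $\overline X{}^F$ and the subcomplex $X^F$.
\end{proof}

\section{Dynamics on the boundary}\label{sec:dyn}

This section is devoted to part (2) of Theorem \ref{conical}. The outline is the familiar one for rank one isometries of ${\rm CAT}(0)$ spaces, with bounded errors replaced by sublinear ones.

The orbit map $G\to E$ is a quasi-isometry. Let $\phi\in G$ be a \emph{Morse element}. This means that $k\mapsto y_k=\phi^kv$ is a quasi-geodesic, and that quasi-geodesics with endpoints on $Y=\{y_k\mid k\in\Z\}$ stay within a distance of $Y$ which only depends on their constants. Call a point of $Y$ closest to $x\in E$ a \emph{foot} of $x$. We use two consequences of the Morse property. The first is standard, and the second is \cite[Theorem 1.4]{ACGH17}.
\begin{enumerate}
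\item[(M1)] There is $B>0$ such that for $j\leq k$, every geodesic between $y_j$ and $y_k$ has Hausdorff distance at most $B$ from $\{y_j,\dots,y_k\}$.
\item[(M2)] There is a nondecreasing function $\kappa$ with $\kappa(t)=o(t)$ such that if $d(x,x')\leq d(x,Y)$, then any feet of $x$ and $x'$ are at most $\kappa(d(x,Y))$ apart.
\end{enumerate}

\begin{lemma}\label{pass}
Let $L_i\to\infty$, and let $c_i$ be paths of length $O(L_i)$ at distance $O(L_i)$ from $Y$. Assume that the endpoints of $c_i$ have feet $y_{j_i},y_{k_i}$ at distance at least $\delta L_i$, for a fixed $\delta>0$. If $l_i$ lies in the closed interval between $j_i$ and $k_i$, then $d(y_{l_i},c_i)=o(L_i)$.
\end{lemma}
\begin{proof}
Fix $\eta>0$. Cut $c_i$ into a bounded number of pieces of length at most $\eta L_i$, and choose feet for the division points, using the given ones at the ends. Call a division point \emph{near} if its distance to $Y$ is less than $\eta L_i$. If two consecutive division points are near, their feet are at most $3\eta L_i$ apart. Otherwise their feet are $o(L_i)$ apart, by (M2).

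Hence for large $i$ there are near points, and every chosen foot is within $o(L_i)$ of the foot of a near point. It is then within $2\eta L_i$ of $c_i$. The point $y_{l_i}$ lies between two consecutive feet on the quasi-geodesic $Y$. So for large $i$ it is within $C\eta L_i$ of $c_i$, where $C$ only depends on $Y$. As $\eta$ was arbitrary, the lemma follows.
\end{proof}

\begin{lemma}\label{ns}
As $k\to\pm\infty$, the points $y_k$ converge to distinct points $\phi^\pm\in Z$. For any neighborhoods $U^\pm$ of $\phi^\pm$ in $\overline X$, we have $\phi^k(\overline X\setminus U^-)\subset U^+$ for all large $k$.
\end{lemma}
\begin{proof}
If $k_i'\geq k_i\to\infty$, then $(y_{k_i})\sim(y_{k_i'})$ by (M1) and Lemma \ref{asymp}. Hence $\phi^+$ exists, and similarly $\phi^-$. By (M1),
\begin{equation}\label{ray}
\{p_n\phi^\pm\mid n\geq0\}\text{ has finite Hausdorff distance from }\{y_{\pm k}\mid k\geq0\}.
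\end{equation}
In particular $\phi^+\neq\phi^-$.

We claim that $x_i\to\phi^\pm$ whenever $x_i\in E$ has a foot $a_i=y_{k_i}$ with $k_i\to\pm\infty$. Put $L_i=|a_i|$ and $n_i=\lceil L_i\rceil+2$. If $d(a_i,x_i)\leq n_i$, let $c_i=[v,x_i]$. Otherwise let $c_i$ be the initial segment of $[v,x_i]$ which ends at $r_{n_i}x_i$. In this second case, $r_{n_i}^{a_i}x_i$ has the foot $a_i$ and distance $n_i$ from $Y$, and by Lemma \ref{estimate} it is within $n_i$ of $r_{n_i}x_i$. By (M2), in both cases the endpoint of $c_i$ has a foot within $o(L_i)$ of $a_i$. Lemma \ref{pass} gives $d(a_i,[v,x_i])=o(L_i)$, and Lemma \ref{asymp} yields the claim.

We may assume that $U^\pm$ are closed. By the claim, there is $k_0$ such that $x\in X$ lies in $U^\pm$ as soon as $\iota x$ has a foot $y_k$ with $\pm k\geq k_0$. Thus $\phi^k(X\setminus U^-)\subset U^+$ for $k\geq2k_0$. The lemma follows because $X$ is dense.
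\end{proof}

\begin{lemma}\label{dense}
If $h_i\in G$ and $h_iv\to z\in Z$, then along a subsequence $h_i\phi^+\to z$ or $h_i\phi^-\to z$.
\end{lemma}
\begin{proof}
Put $a_i=h_i^{-1}v$ and $L_i=|a_i|=|h_iv|$. After passing to a subsequence and perhaps inverting $\phi$, each $a_i$ has a foot with nonpositive index. Let $n_i=\lceil CL_i\rceil$ for a large constant $C$. Choose $k_i>0$ so large that $|y_{k_i}|\geq n_i$ and that $\pi(h_iy_{k_i})$ is within $1/i$ of $h_i\phi^+$ in $\overline X$.

By Lemma \ref{estimate} and (M1), the point $r_{n_i}^{a_i}y_{k_i}$ is within $L_i+B+2$ of some $y_k$ with $k\geq0$ and $|y_k|\geq n_i-B$. Its feet are within $2(L_i+B+2)$ of $y_k$. If $C$ is large in terms of $Y$, then their indices are at least $L_i$ for large $i$. Apply Lemma \ref{pass} with $l_i=0$ to the segment of $[a_i,y_{k_i}]$ from $a_i$ to $r_{n_i}^{a_i}y_{k_i}$. It gives $d(v,[a_i,y_{k_i}])=o(L_i)$, that is, $d(h_iv,[v,h_iy_{k_i}])=o(L_i)$. By Lemma \ref{asymp} we have $h_iy_{k_i}\to z$, and so $h_i\phi^+\to z$.
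\end{proof}

\begin{lemma}\label{stab}
If $h\in G$ fixes one of the points $\phi^\pm$, then $h$ commutes with a nontrivial power of $\phi$ and fixes both points.
\end{lemma}
\begin{proof}
Assume $h\phi^+=\phi^+$. As $k\to\infty$, we have $r_n(hy_k)\to p_n\phi^+$ and $r_n^{hv}(hy_k)\to hp_n\phi^+$. Lemma \ref{estimate} gives $d(p_n\phi^+,hp_n\phi^+)\leq|hv|+2$ for all $n$. By \eqref{ray} and metric properness, $\phi^{-k}h\phi^k$ takes only finitely many values for $k\geq0$. So $h$ commutes with some $\phi^l$, $l>0$. Then $d(hy_{kl},y_{kl})$ does not depend on $k\in\Z$, and $h$ fixes $\phi^-$.
\end{proof}

\begin{proof}[Proof of part (2) of Theorem \ref{conical}]
Since $G$ is not virtually cyclic, there are points of $E$ arbitrarily far from $Y$. Translating by powers of $\phi$, we may assume that they have the foot $v$. A limit point $z\in Z$ of these points satisfies $d(p_nz,Y)=n$, so $z\neq\phi^\pm$ by \eqref{ray}. By Lemma \ref{ns} its orbit is infinite, and hence $Z$ is infinite. Every point of $Z$ is a limit of points of $Gv$, so $G\phi^+\cup G\phi^-$ is dense by Lemma \ref{dense}. By Lemma \ref{stab}, both of these orbits are infinite.

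A nonempty closed invariant subset of $Z$ therefore contains a point different from $\phi^\pm$. By Lemma \ref{ns} it contains $\phi^+$ and $\phi^-$, so it equals $Z$. Thus the action is minimal.

Let $\nu$ be a probability measure on $Z$ and let $\eta>0$. Since $G\phi^-$ is infinite, some translate $\nu'$ of $\nu$ gives mass less than $\eta$ to $\phi^-$. By Lemma \ref{ns}, the measures $\phi^k_*\nu'$ converge to a measure which gives mass more than $1-\eta$ to $\phi^+$. This proves strong proximality.

Suppose that $h$ fixes a nonempty open subset of $Z$ pointwise. After conjugating $h$, this set contains $\phi^+$. By Lemma \ref{stab}, the fixed point set of $h$ contains $\phi^-$ and is invariant under a nontrivial power of $\phi$. By Lemma \ref{ns} it is all of $Z$. So $h$ lies in the kernel $N$ of the action.

If $N$ were infinite, the limit points of $Nv$ would form a nonempty closed subset of $Z$. This set is $G$-invariant since $N$ is normal, so it equals $Z$. But by Lemma \ref{dense} it is contained in $\{\phi^+,\phi^-\}$. Hence $N$ is finite. Conversely, an element of a finite normal subgroup moves the points of $Gv$ a bounded distance, so it lies in $N$.
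\end{proof}

\section{Recognizing the ball}\label{sec:ball}

We now prove Theorem \ref{ball}. We write ENR for Euclidean neighborhood retract, and $LC^1$ for locally path connected and locally simply connected. The following classical results are used.

\begin{enumerate}
\item[(T1)] A finite dimensional compact metric space is an ENR if it is $LC^1$ and locally connected in all degrees for integral \v Cech homology \cite{Hu35,Ne50}.
\item[(T2)] A connected ENR homology manifold of dimension at least five is a manifold if it has a point with a Euclidean neighborhood and has the \emph{disjoint disks property}. This property says that any two maps of $\D^2$ can be approximated by maps with disjoint images. The statement combines theorems of Quinn \cite{Q87} and Edwards \cite{Dav86,DH07}.
\item[(T3)] Let $\Sigma$ be a closed $(n-1)$-manifold embedded in an $n$-manifold $W$ without boundary, $n\geq5$. If small loops in $W\setminus\Sigma$ contract in small subsets of $W\setminus\Sigma$, then $\Sigma$ is locally flat. This is due to \v Cernavski\u\i\ and Daverman, see \cite[Section 7.6]{DV09}.
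\end{enumerate}

A compact nowhere dense subset $A$ of a locally compact metric space $W$ is called $LCC^1$ if the following holds. Every neighborhood $U$ of a point of $A$ contains a neighborhood $V$ of this point such that for $k=0,1$, every map $S^k\to V\setminus A$ extends to a map $\D^{k+1}\to U\setminus A$. For example, a $\cZ$-set in a compact ENR is $LCC^1$. The next lemma goes back to Eilenberg and Wilder \cite{EW42}.

\begin{lemma}\label{lcc}
Let $A$ be $LCC^1$ in $W$, and let $W\setminus A$ be a manifold of dimension at least five. Then maps of $S^1$ and $\D^2$ to $W$ can be approximated by maps to $W\setminus A$. Moreover, $W$ is $LC^1$ and has the disjoint disks property.
\end{lemma}
\begin{proof}
The extension property holds uniformly on compact subsets of $W$. To approximate a map, triangulate the domain finely, move the vertices off $A$, and extend over the edges and then over the triangles. General position in $W\setminus A$ now gives the disjoint disks property.

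Given a map $S^k\to W$ with small image, $k\leq1$, choose a rapidly converging sequence of approximations in $W\setminus A$. Fill in the first one, and join consecutive ones by homotopies which are built cell by cell in the same way. The tracks of these homotopies have diameters tending to zero, so together they form a small filling of the given map.
\end{proof}

Let $M,\overline M,Z$ be as in Theorem \ref{ball}. Put $\Sigma=\partial M\cup Z$ and $\mathring M=\overline M\setminus\Sigma$. By cocompactness and condition (4) of Definition \ref{ez}, $\partial M$ is dense in the compact set $\Sigma$. In particular, $\Sigma$ is connected.

An equivariant collar gives a homotopy which instantly pushes $M$ into $\mathring M$. By (4), it extends to $Z$ by the identity. Composing it with $\Psi_t$ shows that $\Sigma$ is a $\cZ$-set in $\overline M$. Consequently $U\setminus\Sigma\to U$ is a weak homotopy equivalence for every open set $U\subset\overline M$.

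\begin{lemma}\label{zlcc}
$Z$ is $LCC^1$ in $\Sigma$.
\end{lemma}
\begin{proof}
The action is free, and $\partial M$ is connected and simply connected. So there is an equivariant retraction $\varrho:M^{(2)}\cup\partial M\to\partial M$, where $M^{(2)}$ is the $2$-skeleton.

Let $k\leq1$, and consider a map $S^k\to\partial M$ with image close to $z\in Z$. Since $Z$ is $LCC^1$ in $\overline M$, it extends to a map $\D^{k+1}\to M$ with image close to $z$. Push this extension into $M^{(2)}\cup\partial M$ relative to $S^k$, moving each point within a simplex, and then apply $\varrho$. By cocompactness there is a fixed compact set $K\subset M$ such that the old and the new image of any point lie in a common translate of $K$. Translates of $K$ which come close to $z$ have small diameter in $\overline M$. So the new extension, which lies in $\partial M$, is still close to $z$.
\end{proof}

\begin{lemma}\label{sphere}
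$\Sigma$ is a closed simply connected manifold of dimension $n-1$.
\end{lemma}
\begin{proof}
By Lemmas \ref{lcc} and \ref{zlcc}, $\Sigma$ is $LC^1$ and has the disjoint disks property. Every loop in $\Sigma$ is homotopic into $\partial M$, so $\Sigma$ is simply connected. By (T2), it remains to show that $\Sigma$ is an ENR homology manifold.

For compact $C\subset\overline M$, duality in $\mathring M$ gives isomorphisms
\begin{equation}\label{dual}
\check H^k(C,C\cap\Sigma)\cong H_{n-k}(\mathring M,\mathring M\setminus C)\cong H_{n-k}(\overline M,\overline M\setminus C),
\end{equation}
which are natural in $C$. Let $C_0$ be a compact neighborhood of $z\in\Sigma$ in $\overline M$. Since $\Sigma$ is a $\cZ$-set, the identity of $\overline M$ is homotopic, relative to $\overline M\setminus C_0$, to a map which misses $z$. This map misses a compact neighborhood $C_1\subset C_0$ of $z$. By \eqref{dual}, the restriction $\check H^*(C_0,C_0\cap\Sigma)\to\check H^*(C_1,C_1\cap\Sigma)$ vanishes. Choose a compact neighborhood $C_2\subset C_1$ of $z$ which is contractible in $C_1$.

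Take a reduced cohomology class on $C_0\cap\Sigma$. Its restriction to $C_1\cap\Sigma$ has zero coboundary, so it extends to $C_1$. Hence the class vanishes on $C_2\cap\Sigma$. Thus $\Sigma$ is cohomologically locally connected in all degrees. By the universal coefficient sequence \cite{Mi95}, the composition of two inclusions of compacta which are trivial in reduced cohomology is trivial in reduced Steenrod homology. Steenrod homology surjects naturally onto \v Cech homology. So (T1) applies, and $\Sigma$ is an ENR.

Now consider the exact sequence in Borel--Moore homology for the closed subset $U\cap\Sigma$ of $U$, and pass to the direct limit over the open neighborhoods $U$ of $z$. Since $H_*(\overline M,\overline M\setminus\{z\})=0$, we obtain
\[H_k(\Sigma,\Sigma\setminus\{z\})\cong\varinjlim H^{BM}_{k+1}(U\setminus\Sigma)\cong\varinjlim H^{n-k-1}(U\setminus\Sigma)\cong\varinjlim H^{n-k-1}(U).\]
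By local contractibility of $\overline M$, the last group is $\Z$ for $k=n-1$ and zero otherwise.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ball}]
Attach an exterior collar to obtain the ENR $W=\overline M\cup_\Sigma(\Sigma\times[0,1))$. By Lemma \ref{sphere}, $W\setminus Z$ is an $n$-manifold. At a point of $\Sigma$, the local homology of both pieces vanishes. The Mayer--Vietoris sequence therefore shows that $W$ is a homology $n$-manifold.

We check that $Z$ is $LCC^1$ in $W$. A point of $W\setminus Z$ close to $z\in Z$ can be joined to $\Sigma\times(0,1)$ by a small path in $W\setminus Z$, through a point of $\partial M$ if it lies in $M$. This gives the case $k=0$.

Next consider a loop in $W\setminus Z$ close to $z$. If it lies in $M$, it contracts in $M$ close to $z$. Otherwise, after a small homotopy in a collar of $\partial M$, it meets $\mathring M$ in finitely many arcs with endpoints in $\partial M$. By Lemma \ref{zlcc}, the endpoints of such an arc are joined by a path in $\partial M$ close to $z$. The arc is homotopic to this path in $M$ close to $z$, since $Z$ is $LCC^1$ in $\overline M$. The loop can now be pushed into $\Sigma\times(0,1)$ and contracted there, close to $z$.

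By Lemma \ref{lcc} and (T2), $W$ is a manifold. Small loops on either side of $\Sigma$ contract in small sets on that side; for $\mathring M$ this holds because $\Sigma$ is a $\cZ$-set. By (T3), $\overline M$ is a manifold with boundary $\Sigma$. It is compact and contractible, its boundary is simply connected, and $n\geq6$. By the topological $h$-cobordism theorem \cite{KS77}, it is a ball.
\end{proof}

\section{Groups without a $\cZ$-structure}\label{sec:counter}

In this section we prove Theorem \ref{counter}. We first show that a $\cZ$-structure limits how often a loop can wind around a compact set. We then construct a group in which this limit is exceeded.

\subsection{An obstruction}

\begin{lemma}\label{obstruction}
Let $Y$ be a finite aspherical complex or a closed aspherical manifold whose fundamental group has a $\cZ$-structure. Let $X$ be its universal cover, and let $X_1\subset X$ be the preimage of a finite graph embedded in $Y$. Let $K\subset X\setminus X_1$ be compact, and let $f:X\setminus K\to Q$ be a continuous map to a closed Riemannian manifold.

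Suppose that $\lambda_n$ are edge loops in $X_1$ of length $O(n)$, and that the number of times $\lambda_n$ crosses an edge is bounded independently of $n$ and of the edge. Then $f\circ\lambda_n$ is freely homotopic to a loop of length $o(n)$.
\end{lemma}
\begin{proof}
The boundary of a $\cZ$-structure can be attached to any contractible ENR on which the group acts freely, properly and cocompactly, and the result is again a $\cZ$-structure \cite[Lemma 1.4]{B96}. So we have a $\cZ$-structure $\overline X=X\cup Z$, with a homotopy $\Psi_t$ as in Definition \ref{ez}.

Let $U$ be an open neighborhood of $K$ with compact closure in $X$. There is $t_0>0$ such that $\Psi_t(\overline X\setminus U)$ misses $K$ for $t\leq t_0$. Choose a continuous function $\tau:\overline X\to[0,t_0]$ which vanishes on $U$ and is positive on $Z$. Then $f'(x)=f(\Psi_{\tau(x)}(x))$ is defined and continuous on $\overline X\setminus K$, and on $X\setminus K$ it is homotopic to $f$.

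For an edge $e$ of $X_1$, let $l(e)$ be the least length of a path homotopic to $f'|e$ relative to its endpoints. The map $f'$ is uniformly continuous on the compact set $X_1\cup Z$. By condition (4) of Definition \ref{ez}, for each $\eta>0$ we have $l(e)<\eta$ for all but finitely many edges. The exceptional edges are crossed a bounded number of times. So $f\circ\lambda_n$ is homotopic to a loop of length at most $\eta\cdot{\rm length}(\lambda_n)+C_\eta$, where $C_\eta$ does not depend on $n$.
\end{proof}

\subsection{The group}
We start with the free group $F$ on $a_1,a_2,b_1,b_2,c_1,c_2,q$ and form HNN extensions along free subgroups of finite rank. For a pair $x=(x_1,x_2)$ of group elements and $i\in\Z$, put $w_i(x)=x_1^ix_2^{-i}$. Define the elements
\[u_i=w_i(a)w_i(b)^{-1},\qquad v_i=w_i(a)w_i(c)^{-1},\qquad\eta_i=u_{i+1}\,q\,v_i^{-1}\]
of $F$, and let $D=\langle\eta_i\mid i\in\Z\rangle$. We write ${}^hx=hxh^{-1}$.

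\noindent{\bf Step 1.} Add generators $s_1,s_2$, and abbreviate $\alpha_j=a_js_j$, $\beta_j=b_js_j$, $\gamma_j=c_js_j$. Impose the $12$ relators which say that each $s_j$ commutes with $a_1,a_2,b_1,b_2,c_1,c_2$, and the two relators
\[R_j=\beta_j\,q\,\gamma_j^{-1}q^{-1}\qquad(j=1,2).\]
The relator $R_j$ says that $s_jqs_j^{-1}=b_j^{-1}qc_j$. So the resulting group $A$ is a semidirect product of $F$ with the free group on $s_1,s_2$. Put $P=\langle\alpha_1,\alpha_2,q\rangle<A$.

\begin{lemma}\label{free1}
The elements $\alpha_1,\alpha_2,q$ and $\eta_i$, $i\in\Z$, form a basis of a free subgroup of $A$. In particular $\langle P,D\rangle=P*D$.
\end{lemma}
\begin{proof}
View $A$ as the HNN extension of the product of free groups
\[\langle a_1,a_2,b_1,b_2,c_1,c_2\rangle\times\langle s_1,s_2\rangle\]
with stable letter $q$ and associated subgroups $\langle\beta_1,\beta_2\rangle$ and $\langle\gamma_1,\gamma_2\rangle$. Projection to the first factor shows that the six elements $\alpha_j,\beta_j,\gamma_j$ freely generate a subgroup $V$. It contains both associated subgroups. By Britton's lemma,
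\[\langle V,q\rangle=\langle V,q\mid q^{-1}\beta_jq=\gamma_j,\ j=1,2\rangle.\]
This is the free group on $\alpha_1,\alpha_2,\beta_1,\beta_2,q$.

The commutation relators give
\begin{equation}\label{comm}
w_i(\alpha)=u_iw_i(\beta)=v_iw_i(\gamma).
\end{equation}
Together with $qw_i(\gamma)=w_i(\beta)q$, this yields
\[\eta_i=w_{i+1}(\alpha)\,\delta_i\,q\,w_i(\alpha)^{-1},\qquad\delta_i=w_{i+1}(\beta)^{-1}w_i(\beta)=\beta_2^i(\beta_2\beta_1^{-1})\beta_2^{-i}.\]
The $\delta_i$ freely generate a subgroup of $\langle\beta_1,\beta_2\rangle$. So $\alpha_1,\alpha_2,q$ and the $\delta_i$ form a free basis. Multiplying each $\delta_i$ on both sides by elements of $P$ gives another one.
\end{proof}

\noindent{\bf Step 2.} Define $\theta:F\to F$ by
\begin{gather*}
a_1\mapsto a_1,\qquad a_2\mapsto{}^{a_1}a_2,\qquad b_2\mapsto{}^{a_1a_2^{-1}}b_2,\qquad b_1\mapsto{}^{a_1a_2^{-1}b_2}b_1,\\
c_2\mapsto{}^{a_1a_2^{-1}}c_2,\qquad c_1\mapsto{}^{a_1a_2^{-1}c_2}c_1,\qquad q\mapsto u_1qv_1^{-1}.
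\end{gather*}
Each generator is multiplied on both sides by words in the preceding ones, so $\theta$ is an automorphism. From $u_i=a_1^ia_2^{-i}b_2^ib_1^{-i}$ we compute
\[\theta(u_i)=a_1^{i+1}a_2^{-i-1}b_2^{i+1}b_1^{-i}\,b_2^{-1}a_2a_1^{-1}=u_{i+1}u_1^{-1}.\]
Likewise $\theta(v_i)=v_{i+1}v_1^{-1}$, and hence $\theta(\eta_i)=\eta_{i+1}$ for all $i\in\Z$. Add a stable letter $r$, with the seven relators $rer^{-1}=\theta(e)$ for the generators $e$ of $F$. These relators alone imply
\begin{equation}\label{rrel}
\eta_i=r^i\eta_0r^{-i},\qquad u_n=r^n(r^{-1}u_1)^n\quad(n\geq0).
\end{equation}
By Lemma \ref{free1} and the exponent sum in $r$, the subgroup $L=\langle\eta_0,r\rangle=D\rtimes\langle r\rangle$ is free of rank two, and $L\cap A=D$.

\noindent{\bf Step 3.} Add a stable letter $y$ which commutes with $L$, using the two relators $[y,\eta_0]$ and $[y,r]$. This device for amalgamating along the infinitely generated group $D$ with finitely many relators is taken from Higman \cite{Hi61}.

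\begin{lemma}\label{free2}
The subgroup $C=\langle P,yFy^{-1}\rangle$ equals $P*yFy^{-1}$, a free group of rank ten.
\end{lemma}
\begin{proof}
We have $L\cap A=L\cap F=D$. By Britton's lemma, an alternating product of elements of $A\setminus D$ and $y(F\setminus D)y^{-1}$ is nontrivial. Thus $\langle A,yFy^{-1}\rangle=A*_DyFy^{-1}$. The subgroup $P*D$ of $A$ contains the amalgamated subgroup. So
\[C=(P*D)*_DyFy^{-1}=P*yFy^{-1}.\qedhere\]
\end{proof}

\noindent{\bf Step 4.} By Lemma \ref{free2}, we can define an automorphism $\Theta$ of $C$ by
\[\alpha_1\mapsto\alpha_1,\qquad\alpha_2\mapsto{}^{\alpha_1}\alpha_2,\qquad q\mapsto{}^{\alpha_1\alpha_2^{-1}}q,\qquad yey^{-1}\mapsto y\theta(e)y^{-1}\quad(e\in F).\]
As in Step 2, we have $\Theta(w_i(\alpha))=w_{i+1}(\alpha)w_1(\alpha)^{-1}$. Therefore
\begin{equation}\label{trel}
\Theta^i(q)=w_i(\alpha)\,q\,w_i(\alpha)^{-1},\qquad\Theta^i(y\eta_0y^{-1})=y\eta_iy^{-1}.
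\end{equation}
Add a stable letter $t$, with the ten relators $tet^{-1}=\Theta(e)$ for the basis elements $e$ of $C$. Here $\Theta(e)$ is spelled as a word in this basis.

The resulting group $\Gamma$ has $12$ generators and $14+7+2+10=33$ relators. Let $Y$ be the presentation complex and $X$ its universal cover. For each stable letter we have attached the product of a finite rose with an interval, along two $\pi_1$-injective maps. Hence $Y$ is aspherical \cite{SW79}. Finite asymptotic dimension is preserved by HNN extensions \cite{BD01}, so $\Gamma$ has finite asymptotic dimension.

\subsection{The loops}
Let $p$ be an interior point of the $2$-cell of $X$ whose boundary is the loop $R_1$ based at $1\in\Gamma$. Since $X$ is contractible, $H_1(X\setminus\{p\})\cong H_2(X,X\setminus\{p\})\cong\Z$, and this loop is a generator. We call the class of a loop in this group its \emph{winding number}. For $n\geq 1$ consider the word
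\[\lambda_n=(q\,y\eta_0^{-1}y^{-1}\,t)^n\;t^{-n}\;r^n\;(r^{-1}u_1)^n.\]

\begin{lemma}\label{wind}
The word $\lambda_n$ is trivial in $\Gamma$. The edge loop which it defines at $1$ has length $O(n)$ and winding number $n-1$. It crosses each edge a uniformly bounded number of times.
\end{lemma}
\begin{proof}
Write $\equiv$ for equality of words modulo the relators \emph{other than} $R_1$. Loops related by $\equiv$ are homotopic in $X\setminus\{p\}$. By \eqref{rrel} and the relators of Step 3, we have $y\eta_iy^{-1}\equiv\eta_i$. Using \eqref{rrel} and \eqref{trel}, we obtain
\[\lambda_n\equiv\Bigl(\prod_{i=0}^{n-1}t^i\,q\,y\eta_0^{-1}y^{-1}\,t^{-i}\Bigr)u_n\equiv\Bigl(\prod_{i=0}^{n-1}w_i(\alpha)\,q\,w_i(\alpha)^{-1}\eta_i^{-1}\Bigr)u_n.\]
By \eqref{comm} and the relator $R_2$,
\[w_i(\alpha)\,q\,w_i(\alpha)^{-1}\equiv u_i\,w_i(\beta)\,q\,w_i(\gamma)^{-1}v_i^{-1}\equiv u_i\,\beta_1^i\,q\,\gamma_1^{-i}\,v_i^{-1}.\]
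Since $\eta_i^{-1}=v_iq^{-1}u_{i+1}^{-1}$ and $u_0=1$, the product telescopes to
\[\lambda_n\equiv\prod_{i=0}^{n-1}\beta_1^i\,q\,\gamma_1^{-i}q^{-1}.\]
The $i$-th factor is freely equal to the product of the words $\beta_1^jR_1\beta_1^{-j}$ for $j=i-1,\dots,0$. So $\lambda_n$ is trivial in $\Gamma$. As $\beta_1$ has infinite order, the loop $\beta_1^jR_1\beta_1^{-j}$ has winding number $1$ for $j=0$ and $0$ otherwise. Each factor with $i\geq1$ thus contributes $1$, and the total is $n-1$.

Finally, $\lambda_n$ is a concatenation of four periodic paths. Each period contains the stable letter $t$ or $r$ exactly once and otherwise only earlier generators, so it has infinite order in $\Gamma$. Such a path crosses any edge at most as many times as its period has letters.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
(1) Choose $f:X\setminus\{p\}\to S^1$ which induces an isomorphism on $H_1$. By Lemma \ref{wind}, every loop homotopic to $f\circ\lambda_n$ has length at least $2\pi(n-1)$. By Lemma \ref{obstruction}, $\Gamma$ has no $\cZ$-structure.

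(2) There is a compact contractible smooth $d$-manifold $W$ whose boundary $Q$ has the fundamental group of the Brieskorn sphere $\Sigma(2,5,7)$. For $d=4$, this homology sphere itself bounds a contractible manifold \cite{AK79}. For $d\geq5$, remove an open ball from it, multiply by $\D^{d-3}$ and take the boundary. The result is a homology $(d-1)$-sphere with the same fundamental group. After a connected sum with a homotopy sphere, it bounds a contractible manifold \cite{Ke69}.

The group $\pi_1(Q)$ surjects onto the Fuchsian $(2,5,7)$ triangle group. Choose an embedded circle $\mu\subset Q$ whose class maps to a hyperbolic element. Its translation length is positive, so there is $c>0$ such that every loop freely homotopic to $\mu^n$ has length at least $cn$.

Thicken the $1$-skeleton of $Y$ to an orientable $d$-dimensional handlebody, and represent the relators by disjoint embedded circles in its boundary. Attach $2$-handles along all of them except $R_1$. In place of the last handle, attach $W$ by identifying a tubular neighborhood of $\mu$ with one of the circle $R_1$. Since $W$ is contractible, the resulting compact manifold $N$ is homotopy equivalent to $Y$. Its universal cover $\widetilde N$ contains the loops $\lambda_n$.

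Identify $W$ with the lift which corresponds to the cell containing $p$, and let $K\subset W$ be the complement of an open collar of $Q$. The closure of $\widetilde N\setminus W$ is homotopy equivalent to $X\setminus\{p\}$. So it has a map to the circle $\mu$ which computes the winding number. On the attaching region, this map is homotopic in $Q$ to the inclusion. By the homotopy extension property, it can be combined with the collar projection $W\setminus K\to Q$. We obtain a map $f:\widetilde N\setminus K\to Q$ such that $f\circ\lambda_n$ is freely homotopic to $\mu^{n-1}$.

The reflection group trick of Davis \cite[Chapters 8 and 11]{Da08} embeds $N$ in a closed aspherical $d$-manifold $M$. Its universal cover $\widetilde M$ is a locally finite union of copies of $\widetilde N$ with disjoint interiors. These can be enumerated, beginning with $\widetilde N$, so that each further copy meets the union of the earlier ones in a disk in its boundary. Retract each further copy onto this disk. Composing these maps gives a retraction $\widetilde M\to\widetilde N$ which sends $\widetilde M\setminus\widetilde N$ into $\partial\widetilde N$. Hence $f$ extends to $\widetilde M\setminus K$. By Lemma \ref{obstruction} and the choice of $\mu$, the group $\pi_1(M)$ has no $\cZ$-structure.
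\end{proof}

\section{Proof of the main theorem}\label{sec:main}

It remains to verify the hypotheses of Theorems \ref{conical} and \ref{ball} for the mapping class group.

\begin{proof}[Proof of Theorem \ref{main}]
The group $\Mod(S)$ is hierarchically hyperbolic. By Haettel, Hoda and Petyt \cite[Corollary 3.8]{HHP23}, it acts metrically properly and coboundedly on an injective metric space. Such a space is complete and has a conical bicombing which is equivariant under all isometries \cite[Proposition 3.8]{La13}. Pseudo-Anosov elements are Morse \cite{Be06}, and $\Mod(S)$ is not virtually cyclic. Parts (1) and (2) now follow from Theorem \ref{conical}, applied to the cocompact model of Theorem \ref{jw}.

Let $3g-3+m\geq3$, so that $\cT_\epsilon(S)$ has dimension at least six. Its boundary is homotopy equivalent to the curve complex \cite{Iv02}. By Harer \cite{Har86}, the curve complex is homotopy equivalent to a wedge of spheres. Their dimension is $m-4$ if $g=0$, it is $2g-2$ if $m=0$, and it is $2g-3+m$ otherwise. In our range this dimension is at least two, so $\partial\cT_\epsilon(S)$ is connected and simply connected. Theorem \ref{ball}, applied to a torsion free subgroup of finite index, shows that $\overline{\cT}(S)$ is a ball with the stated boundary.

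Finally, let $(\D^k,\Delta)$ be any $\cZ$-structure for $\Mod(S)$. The local homology of $\D^k$ vanishes at the points of a $\cZ$-set, so $\Delta\subset S^{k-1}$. Thus $\Mod(S)$ acts properly discontinuously on the open $k$-ball. By Despotovic \cite{De06}, a contractible manifold with a properly discontinuous action of $\Mod(S)$ has dimension at least $6g-6+2m$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{curve}]
By Theorem 4 and Proposition 7 of \cite{H25}, the compactification of $\cT_\epsilon(S)$ constructed there is an $\EZ$-structure, and the Gromov boundary of the curve complex embeds in its boundary. Apply Theorem \ref{ball} as in the preceding proof.
\end{proof}

For $3g-3+m=2$ the curve complex is not simply connected and the manifolds involved have dimensions three and four. Section \ref{sec:ball} does not apply, and we leave this case open.

\begin{question}
Do the mapping class groups of the five-punctured sphere and of the twice-punctured torus have $\EZ$-structures on $\D^4$?
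\end{question}

\end{document}
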